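\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{amsmath}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\re{\operatorname{Re}}
\def\sig{\operatorname{sig}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[The minimal rank Sard conjecture]{Karpi\'nska's paradox and the minimal rank Sard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The Sard conjecture of sub-Riemannian geometry fails in rank two
[Lerario, Rizzi and Tiberio 2026], but in corank one it holds
generically, in dimension four, and for analytic distributions with a
splittable abnormal foliation [Belotto da Silva, Parusi\'nski and Rifford].
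We give a polynomial distribution of corank one and step two for which any
two points are joined by a singular curve. This disproves the minimal rank
Sard conjecture, also in the analytic category. We also give a smooth
counterexample in the least possible dimension, five. There the endpoints of a
family of singular curves have positive measure, while the curves without
their endpoints form a set of Hausdorff dimension one.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{intro}

Karpi\'nska~\cite{Ka} discovered that the endpoints of a family of curves
in a Julia set can form a much larger set than all the other points of these
curves together. Bergweiler~\cite{Be} found the same behavior for Zorich maps
in three-space. Here we carry this phenomenon, and the construction behind it,
over to the singular curves of a distribution. We use it to disprove the
minimal rank Sard conjecture of Belotto da Silva, Parusi\'nski and Rifford.

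We begin with the conjecture and what is known about it. After that we recall
the result from dynamics which serves as our model, write down the
distributions, and state our theorems.

Let $\Delta$ be a smooth distribution of rank $m$ on a connected manifold of
dimension $n>m$. Its \emph{corank} is $n-m$. We say that $\Delta$ is
\emph{bracket generating} if its sections and their iterated Lie brackets span
every tangent space, and that it has \emph{step two} if brackets of two
sections suffice at every point. A curve of class $W^{1,2}$ is
\emph{horizontal} if it is tangent to $\Delta$ almost everywhere. The horizontal
curves on $[0,1]$ with a given initial point $q$ form a Hilbert manifold, and the
\emph{endpoint map} sends such a curve to its value at~$1$. The critical
points of this map are the \emph{singular curves}. The image of its
differential always contains the fiber of $\Delta$ at the endpoint. A singular
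curve has \emph{minimal rank} if the image is equal to this fiber. We refer
to~\cite{Mo} for background.

The \emph{Sard conjecture} of Zhitomirskii and Montgomery says that, for bracket
generating~$\Delta$, the endpoints of the singular curves starting at $q$ form a
set of measure zero; see~\cite[\S 10.2]{Mo} and~\cite[Problem~III]{Ag}. The
\emph{minimal rank Sard conjecture}~\cite{BPR1} makes this claim only for the
curves of minimal rank. In corank one every singular curve has minimal rank, so
that the two conjectures coincide. The following results are due to
Belotto da Silva, Parusi\'nski and Rifford~\cite{BPR1,BPR2}.

\begin{theorema}
The Sard conjecture holds for distributions of rank three in dimension four and
for generic distributions of corank one. The minimal rank Sard conjecture holds
for real-analytic distributions whose abnormal foliation is splittable.
\end{theorema}

Splittability is a condition on how often leaves return to a transversal. We
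will not need its definition, which can be found in~\cite{BPR1}. For
dimension three we refer to~\cite{ZZ,BFPR}. The Sard conjecture also holds in
all Carnot groups of step two~\cite{LMOPV}.

In rank two, on the other hand, Lerario, Rizzi and Tiberio~\cite{LRT} recently
obtained the following result.

\begin{theoremb}
There is a smooth bracket generating distribution of rank two on $\RR^4$ whose
endpoint map from the origin has no regular values.
\end{theoremb}

Their distribution is neither real-analytic nor equiregular. Wang and
Zelenko~\cite{WZ} then gave an equiregular example of rank two and step five in
dimension nine. Examples of rank two cannot contradict the minimal rank
conjecture; see Remark~\ref{remtwo}.

We now turn to dynamics. A Zorich map is a quasiregular self-map of $\RR^3$
which resembles the exponential function. A \emph{hair} of such a map is a simple
curve that joins a finite endpoint to infinity. Extending work
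of Devaney and Krych~\cite{DK}, McMullen~\cite{Mc} and Karpi\'nska~\cite{Ka},
Bergweiler~\cite[Theorem~1]{Be} proved the following.

\begin{theoremc}
Let $F$ be a Zorich map and let $a>0$ be sufficiently large. Then the points
not attracted to the attracting fixed point of $F-(0,0,a)$ form a union of pairwise
disjoint hairs. The endpoints of the hairs have Hausdorff dimension three, and the
hairs without endpoints have Hausdorff dimension one.
\end{theoremc}

The hairs are obtained from a family of contracting inverse branches, which are
translates of a single map by the elements of a lattice. One composes these
branches in the order given by an itinerary. We shall do the same with the
periods of a Riccati equation in the role of the lattice. The itinerary then records how
often a singular curve winds around each of infinitely many poles.

To write down our main example, let $(x,y,p,a,b)$ be coordinates on $\CC^5$ and put
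\begin{equation}\label{1a}
\theta:=x^2\,dy-(y^2+4ixy)\,dx
\end{equation}
and
\begin{equation}\label{1b}
\omega:=a\,db+xp\,\theta+(x^3-ax^4+bx^5)\,y\,dx .
\end{equation}
With a further real coordinate $z$, the form $dz-\re\omega$ is a
nowhere vanishing $1$-form on $\CC^5\times\RR=\RR^{11}$. Its coefficients are
polynomials with integer coefficients.

\begin{theorem}\label{thm1}
The kernel of $dz-\re\omega$ is a distribution of corank one and step two
on~$\RR^{11}$, and any two points of $\RR^{11}$ are joined by a singular curve of minimal
rank. Moreover, for every $\varepsilon>0$ the singular curves of euclidean length
less than $\varepsilon$ which start at the origin reach a set with non-empty interior.
\end{theorem}

Thus the minimal rank Sard conjecture is false, even for germs of polynomial
distributions, and splittability cannot be omitted in Theorem~A.
If one does not insist on step two, then the variables $a$ and $b$ are not needed.

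\begin{theorem}\label{thm2}
Let $\omega':=xp\,\theta+(x^3+x^4)\,y\,dx$. The kernel of $dz-\re\omega'$ is a
bracket generating distribution of corank one on $\CC^3\times\RR=\RR^7$, and any two
points of $\RR^7$ are joined by a singular curve of minimal rank.
\end{theorem}

In the smooth category we reach the least possible dimension, and
Karpi\'nska's paradox occurs in a form close to Theorem~C.

\begin{theorem}\label{thm3}
There exist a smooth distribution of corank one and step two on $\RR^5$, a compact set
$K\subset\RR^2$ of positive area, and a family $\mathcal F$ of singular curves
$\gamma:[0,1]\to\RR^5$ with $\gamma(0)=0$ such that
\[
\{\gamma(1):\gamma\in\mathcal F\}=K\times\RR^3,
\]
while $\bigcup_{\gamma\in\mathcal F}\gamma([0,1))$ has Hausdorff dimension one.
\end{theorem}

Section~\ref{prelims} contains preliminaries. In section~\ref{hairs} we construct
curves in $\CC^2$ with prescribed integrals, and in section~\ref{lifts} we lift them to
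singular curves. Theorems~\ref{thm1} and~\ref{thm2} are proved in
section~\ref{proof12} and Theorem~\ref{thm3} in section~\ref{proof3}.
Section~\ref{examples} gives examples in other dimensions and coranks.
The proofs do not depend on Theorems~A, B or~C.

The coding by itineraries follows~\cite{Be,DK}. The idea of producing many critical
values from infinitely many choices at smaller and smaller scales goes back to
Whitney~\cite{Wh} and Kupka~\cite{Ku}, and it was applied to endpoint maps
in~\cite{LRT,WZ}. Singular loops created by bump functions at
infinitely many scales, as in section~\ref{proof3}, occur in~\cite{WZ}.
In the polynomial examples the loops come from the poles of a meromorphic
function instead.

Some remarks may help to place the results.

\begin{remark}\label{remtwo}
Let $\Delta$ be bracket generating of rank two, with local frame $X_1,X_2$. Along a
non-constant singular curve the abnormal covectors annihilate $[X_1,X_2]$. If the curve has
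minimal rank, then these covectors span the annihilator of~$\Delta$, so that
$[X_1,X_2]\in\Delta$ at the endpoint. The set where this holds has measure zero. Indeed, at a
density point it would hold to infinite order, and all iterated brackets would
lie in $\Delta$ there. Hence the minimal rank conjecture is true in rank two.
\end{remark}

\begin{remark}
By Remark~\ref{remtwo} and Theorem~A there is no counterexample of corank one in
dimension less than five. So the dimension in Theorem~\ref{thm3} is optimal. The
least dimension of an analytic counterexample of corank one is five, six or seven. We
do not determine which.
\end{remark}

\begin{remark}
The distributions in Theorems~\ref{thm1} and~\ref{thm3} are equiregular. Their
nilpotent approximation at each point is a Carnot group of step two, and thus has the
Sard property~\cite{LMOPV}. We see that this property does not pass from the
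nilpotent approximations to the distribution.
\end{remark}

\begin{remark}
The hairs in Theorem~C are disjoint, and the upper bound for their dimension
requires a delicate covering argument. Our curves share their initial pieces, and this
makes the corresponding bound immediate. Here the work lies in making the curves singular
and in prescribing their endpoints. We make no claim that they minimize length.
\end{remark}

\section{Preliminaries}\label{prelims}

Let $\omega$ be a smooth real $1$-form on $\RR^m$ and let $\Delta$ be the kernel of
$dz-\omega$ on $\RR^m\times\RR$. Then $\Delta$ is spanned by the vector fields
$X_j=\partial_j+\omega(\partial_j)\partial_z$, and
\[
[X_j,X_k]=d\omega(\partial_j,\partial_k)\,\partial_z .
\]
Thus $\Delta$ has step two if $d\omega$ vanishes nowhere. The higher brackets yield the
partial derivatives of the coefficients of $d\omega$. Hence $\Delta$ is bracket generating
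if $\omega$ is polynomial and $d\omega\not\equiv0$.

Every curve $\gamma$ of class $W^{1,2}$ in $\RR^m$ has a unique horizontal lift with a given initial
value of $z$, defined by $z'=\omega(\gamma')$. We call $\gamma$ \emph{characteristic}
if
\[
d\omega_{\gamma(t)}(\,\cdot\,,\gamma'(t))=0\quad\text{for almost all }t.
\]
The following criterion is well known~\cite{Hs,Mo}.

\begin{lemma}\label{lemmachar}
The horizontal lift of a characteristic curve is a singular curve of minimal rank.
\end{lemma}

\begin{proof}
The endpoint map is $\gamma\mapsto\bigl(\gamma(1),z_0+\int_\gamma\omega\bigr)$.
Integration by parts shows that its differential maps a variation $v$ with $v(0)=0$ to
\[
\left(v(1),\ \omega_{\gamma(1)}(v(1))+\int_0^1d\omega_{\gamma(t)}(v(t),\gamma'(t))\,dt\right).
\]
If $\gamma$ is characteristic, then the integral vanishes. The image of the differential
is then the fiber of~$\Delta$.
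\end{proof}

Being characteristic does not depend on the parametrization or the orientation. A
concatenation of finitely many characteristic curves is characteristic. So is an
infinite concatenation of finite total length, once we add its limit point and
parametrize it proportionally to arc length. We write $q\sim q'$ if the points
$q,q'\in\RR^m\times\RR$ are joined by the lift of a Lipschitz characteristic curve.
This is an equivalence relation.

For a holomorphic form $\omega$ we define characteristic curves by the same equation.
They are then also characteristic for $\re\omega$.

Next we introduce the integrals that have to be prescribed. On $\CC^2$ let
\[
\eta_j:=x^jy\,dx .
\]
For a rectifiable curve $\beta:[0,1]\to\CC^2$ put $B(t):=\int_{\beta|[0,t]}\eta_4$ and
\[
S:=\int_\beta\eta_3,\quad B:=\int_\beta\eta_4,\quad A:=\int_\beta\eta_5,\quad
C:=\int_\beta B(t)\,\eta_5 .
\]
We call $\sig\beta:=(S,B,A,C)$ the \emph{signature} of $\beta$; compare Chen~\cite{Ch}.
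Let $N$ be the group $\CC^4$ with the product
\[
(S,B,A,C)(S',B',A',C')=(S+S',\,B+B',\,A+A',\,C+C'+BA').
\]
The signature of a concatenation is the product of the signatures, and reversing a curve
inverts its signature. For $\lambda\in\CC\setminus\{0\}$ the map
\[
\delta_\lambda(S,B,A,C):=(\lambda^5S,\lambda^6B,\lambda^7A,\lambda^{13}C)
\]
is an automorphism of $N$, and
\begin{equation}\label{2a}
\sig(\lambda\beta)=\delta_\lambda(\sig\beta).
\end{equation}
The elements $(0,0,0,C)$ are central, and for $g=(S,B,A,C)$ and $g'=(S',B',A',C')$ we have
\begin{equation}\label{2b}
gg'g^{-1}g'^{-1}=(0,0,0,BA'-B'A).
\end{equation}

Finally we fix the constants
\[
\nu:=-1+4i,\qquad \sigma:=\frac{2\pi i}{\nu}=\frac{8\pi-2\pi i}{17},\qquad
\rho:=e^{-\sigma}.
\]
Then $|\rho|<1$ and $\arg\rho=2\pi/17$. In particular, $\rho^5$, $\rho^6$, $\rho^7$ and their
complex conjugates are six distinct numbers. We abbreviate $\delta:=\delta_\rho$ and put
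\[
h(x,y):=xy(y+\nu x).
\]
For $x\neq0$ and $u:=y/x$ we have
\begin{equation}\label{2c}
\theta=x^2\bigl(x\,du-u(u+\nu)\,dx\bigr)\quad\text{and}\quad h=x^3u(u+\nu).
\end{equation}

\section{Construction of the hairs}\label{hairs}

A piecewise $C^1$ path $\beta$ in $\CC^2$, defined on a compact interval, will be called
\emph{admissible} if $h\neq0$ on $\beta$ and $\theta(\beta')=0$. As $h$ and $\theta$ are
homogeneous, $\lambda\beta$ is then admissible for all $\lambda\neq0$.

Let $w\in\CC^2$ with $h(w)\neq0$. Let $\beta_0,\beta_1,\dots$ be admissible paths from $w$
to $\rho w$, all taken from some finite set. Then the paths
$\beta_0,\rho\beta_1,\rho^2\beta_2,\dots$ fit together and form a curve of finite length
from $w$ to~$0$. We call it the \emph{hair} with \emph{itinerary} $(\beta_k)$. In contrast to the
hairs of Theorem~C, it need not be a simple curve. By~\eqref{2a} its signature is
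\begin{equation}\label{3a}
\lim_{k\to\infty}\ \sig\beta_0\cdot\delta(\sig\beta_1)\cdots\delta^k(\sig\beta_k).
\end{equation}
In this section we show that the signature can be prescribed at will.

\begin{proposition}\label{prop1}
Let $h(w)\neq0$ and let $E\subset N$ be compact. Then there is a finite set of admissible
paths from $w$ to $\rho w$ such that every $v\in E$ is the signature of a hair whose
itinerary is taken from this set.
\end{proposition}

We first solve the equation $\theta=0$. For $t\in\CC\setminus\ZZ$ and $\kappa\neq0$ put
\begin{equation}\label{3b}
u(t):=\frac{\nu e^{2\pi it}}{1-e^{2\pi it}}\quad\text{and}\quad
\Phi(t):=\kappa e^{\sigma t}\,(1,u(t)).
\end{equation}
Since $\sigma\nu=2\pi i$, we have $u'=\sigma u(u+\nu)$. The range of $u$ is
$\CC\setminus\{0,-\nu\}$. It follows from~\eqref{2c} that $\Phi$ maps every polygonal path in
$\CC\setminus\ZZ$ to an admissible path. It also follows that we can choose $\kappa$ and $t_0$ with
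$\Phi(t_0)=w$, and we fix such a choice. Note that
\[
\Phi(t-1)=\rho\,\Phi(t).
\]
Thus the image of a polygonal path from $t_0$ to $t_0-1$ in $\CC\setminus\ZZ$ is an admissible
path $\beta_*$ from $w$ to $\rho w$.

For $0\leq k\leq5$ choose a closed polygonal path in $\CC\setminus\ZZ$, based at $t_0$, which
has winding number $1$ about $-k$ and winding number $0$ about all other integers. Let
$\ell_k$ be its image under $\Phi$, and let $\Gamma$ be the subgroup of $N$ generated by
$\sig\ell_0,\dots,\sig\ell_5$. For every $g\in\Gamma$ we fix a closed admissible path
$\ell(g)$, based at $w$, with signature~$g$.

\begin{lemma}\label{lemmacocompact}
There is a bounded open set $U\subset N$ with $N=\bigcup_{g\in\Gamma}gU$.
\end{lemma}

\begin{proof}
We have
\[
\Phi^*\eta_j=\sigma\kappa^{j+2}e^{(j+2)\sigma t}u(t)\,dt ,
\]
and $u$ has a simple pole with residue $-1/\sigma$ at each integer. By the residue theorem,
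the first three coordinates of $\sig\ell_k$ are
\begin{equation}\label{3c}
-2\pi i\left(\kappa^5\rho^{5k},\ \kappa^6\rho^{6k},\ \kappa^7\rho^{7k}\right).
\end{equation}
A real linear relation between these six vectors would give a non-zero real polynomial of degree at
most five that vanishes at $\rho^5$, $\rho^6$, $\rho^7$ and their conjugates. This is
impossible. Hence the vectors~\eqref{3c} form a basis of $\CC^3$ over $\RR$, and the projection of
$\Gamma$ to $\CC^3$ is a lattice.

The expression $BA'-B'A$ in~\eqref{2b} is $\RR$-bilinear and takes every complex value.
Its values on pairs of the vectors~\eqref{3c} therefore span $\CC$ over~$\RR$. Thus $\Gamma$
contains central elements $(0,0,0,c_1)$ and $(0,0,0,c_2)$ with $c_1,c_2$ linearly
independent over~$\RR$.

Given $v\in N$, we multiply it on the left by an element of $\Gamma$ so that the first three
coordinates lie in a fixed fundamental parallelepiped of the lattice. Then we multiply by a central
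element of $\Gamma$ so that the last coordinate lies in the parallelogram spanned by $c_1$
and~$c_2$. Any bounded open neighborhood $U$ of the product of these two sets has the
required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop1}]
Put $s:=\sig\beta_*$. For $g\in\Gamma$ let $\beta^g$ be the path $\ell(g)$ followed
by~$\beta_*$, so that $\sig\beta^g=gs$. We consider the branches
\[
L_g:N\to N,\quad L_g(v):=g\,s\,\delta(v).
\]
The set $V:=\delta^{-1}(s^{-1}U)$ is bounded and open, and $L_g(V)=gU$. By
Lemma~\ref{lemmacocompact} and compactness there is a finite set $\Gamma_0\subset\Gamma$ with
\[
E\cup\overline V\subset\bigcup_{g\in\Gamma_0}L_g(V).
\]
Let $v\in E$ and put $v_0:=v$. We can choose recursively $g_k\in\Gamma_0$ and $v_{k+1}\in V$ such that
$v_k=L_{g_k}(v_{k+1})$. Then
\[
v=(L_{g_0}\circ\dots\circ L_{g_k})(v_{k+1})
=(g_0s)\,\delta(g_1s)\cdots\delta^k(g_ks)\,\delta^{k+1}(v_{k+1}).
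\]
As $V$ is bounded and $|\rho|<1$, the last factor tends to the identity.
By~\eqref{3a}, the hair with itinerary $(\beta^{g_k})$ has signature~$v$.
\end{proof}

\section{The lifts of the hairs}\label{lifts}

In this section $\omega$ is the form~\eqref{1b}. We lift hairs to characteristic curves
in~$\CC^5$. The only difficulty is to keep the coordinate $p$ under control near the end of the hair.

Put
\[
f:=x^3-ax^4+bx^5,\quad P:=xp,\quad G:=2y+(\nu+3)x .
\]
Then $\omega=a\,db+P\theta+\eta_3-a\eta_4+b\eta_5$ and $d\theta=G\,dx\wedge dy$. Hence
\begin{equation}\label{4a}
d\omega=(da-\eta_5)\wedge(db-\eta_4)+dP\wedge\theta+(PG-f)\,dx\wedge dy .
\end{equation}
Since $dx\wedge\theta=x^2\,dx\wedge dy$, we obtain for $x\neq0$ that
\begin{equation}\label{4b}
d\omega=(da-\eta_5)\wedge(db-\eta_4)+\left(dP+\frac{PG-f}{x^2}\,dx\right)\wedge\theta .
\end{equation}
Thus a curve in $\{x\neq0\}$ is characteristic if it satisfies
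\begin{equation}\label{4c}
\theta=0,\quad da=\eta_5,\quad db=\eta_4,\quad x^2\,dP+PG\,dx=f\,dx .
\end{equation}
Here and below such identities are understood along the curve. The first three
equations imply that
\begin{equation}\label{4d}
\omega=\eta_3+b\,da .
\end{equation}

Suppose that the first three equations in~\eqref{4c} hold and that $h\neq0$. From~\eqref{2c} we
get
\[
\frac{dh}{h}=(3+2u+\nu)\frac{dx}{x}=\frac{G}{x^2}\,dx
\quad\text{and}\quad
\frac{h}{x^2}\,dx=x^2\,du .
\]
With $J:=Ph$, the last equation in~\eqref{4c} is therefore equivalent to
\begin{equation}\label{4e}
dJ=x^2f\,du .
\end{equation}
Since $x^7\,db-x^6\,da=0$, we also have
\[
u\,d(x^2f)=5\eta_3-6a\eta_4+7b\eta_5=5\eta_3-6\,d(ab)+13\,b\,da .
\]
As $xyf=x^2fu$, it follows from~\eqref{4e} that $I:=J-xyf$ satisfies
\begin{equation}\label{4f}
dI=-5\eta_3+6\,d(ab)-13\,b\,da .
\end{equation}
We regard $I=xph-xyf$ as a polynomial on $\CC^5$.

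\begin{lemma}\label{lemmalift}
Let $q=(w,p_0,a_0,b_0)\in\CC^5$ with $h(w)\neq0$. Let $\beta$ be a hair starting at $w$,
with itinerary $(\beta_k)$ and signature $(S,B,A,C)$. Put
\[
a_1:=a_0+A,\quad b_1:=b_0+B,\quad T:=C+b_0A,
\]
and suppose that
\begin{equation}\label{4g}
I(q)=5S+13T-6(a_1b_1-a_0b_0).
\end{equation}
Then $\beta$ lifts to a rectifiable characteristic curve $\gamma$ from $q$ to
$(0,0,0,a_1,b_1)$, and $\int_\gamma\omega=S+T$.

Suppose in addition that $D\subset\{h\neq0\}$ is compact, $M>0$ and $0<|\lambda|\leq1$, that all
$\beta_k$ lie in $\lambda D$ and have length at most $M|\lambda|$, and that $|a_0|,|b_0|\leq M$. Then
the horizontal lift of $\gamma$ has length at most $c|\lambda|$, where $c$ depends only on
$D$ and~$M$.
\end{lemma}

\begin{proof}
The additional hypotheses always hold with $\lambda=1$ and suitable $D$ and $M$, so we may
assume them. We write $c$ for constants depending only on $D$ and $M$, and we put
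$r_k:=|\lambda||\rho|^k$.

We define $a$ and $b$ along $\beta$ by~\eqref{4c}, and then $J$ by~\eqref{4e}, using the initial
values given by~$q$. Before the end of the hair we put $p:=J/(xh)$. This gives a solution of~\eqref{4c}.

On the piece $\rho^k\beta_k$ the modulus and the total variation of $x$ and $y$ are at most~$cr_k$.
Hence the variations of $a$ and $b$ there are at most $cr_k^6$. So $a$ and $b$ are bounded by $c$, and
they tend to $a_1$ and~$b_1$. Moreover, $\int b\,da=T$. Now~\eqref{4f} and~\eqref{4g} show that
$I\to0$ at the end of the hair. Since $xyf\to0$, we conclude that $J\to0$.

On $\rho^k\beta_k$ we have $|f|\leq cr_k^3$. The function $u$ is homogeneous of degree zero, so
its variation on this piece is at most~$c$. By~\eqref{4e} the variation of $J$ is at most $cr_k^5$. As
$J\to0$, summation over the later pieces yields $|J|\leq cr_k^5$ on $\rho^k\beta_k$. The function
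$1/(xh)$ is homogeneous of degree $-4$, so its modulus and its variation on $\rho^k\beta_k$ are at most
$cr_k^{-4}$. Therefore the modulus and the variation of $p$ on $\rho^k\beta_k$ are at most $cr_k$.

Thus $p\to0$, and $\gamma$ has length at most $c\sum_k r_k\leq c|\lambda|$. Finally, \eqref{4d} gives
$\int_\gamma\omega=S+T$. It also shows that the variation of $z$ along the $k$-th piece of the horizontal
lift is at most~$cr_k^5$.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{proof12}

We start with Theorem~\ref{thm1}. Since $d\omega(\partial_a,\partial_b)=1$, the form
$d\re\omega$ vanishes nowhere, and the distribution has step two. Let
\[
Z:=\{(x,y,p,a,b,z)\in\CC^5\times\RR:\ x=y=p=0\}.
\]

\begin{lemma}\label{lemmageneric}
Let $q=(w,p_0,a_0,b_0)$ with $h(w)\neq0$, and let $z_0\in\RR$. Then $(q,z_0)$ is equivalent to
every point of~$Z$.
\end{lemma}

\begin{proof}
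Let $(0,0,0,a_1,b_1,z_1)\in Z$ be given. Put $A:=a_1-a_0$ and $B:=b_1-b_0$. The equation
$S+T=z_1-z_0$ and the equation~\eqref{4g} form a linear system for $S$ and $T$ with
determinant~$8$. We solve it and put $C:=T-b_0A$. By Proposition~\ref{prop1} there is a hair
starting at $w$ with signature $(S,B,A,C)$. The conclusion follows from Lemma~\ref{lemmalift}.
\end{proof}

In particular, all points of $Z$ are equivalent. It remains to consider the three complex hyperplanes on
which $h$ vanishes.

\begin{lemma}\label{lemmaspecial}
Let $q=(x_0,y_0,p_0,a_0,b_0)$ with $h(x_0,y_0)=0$, and let $z_0\in\RR$. Then $(q,z_0)$ is
equivalent to some point of~$Z$.
\end{lemma}

\begin{proof}
On the hyperplane $x=0$ we have $P=f=0$, $\eta_4=\eta_5=0$, $dP=p\,dx$ and
$\theta=-y^2\,dx$. Hence $d\omega=da\wedge db$ there by~\eqref{4a}. If $x_0=0$, then the segment from
$q$ to $(0,0,0,a_0,b_0)$ is thus characteristic.

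Now let $x_0\neq0$. Then $y_0=u_0x_0$ with $u_0\in\{0,-\nu\}$. By~\eqref{2c}, the form $\theta$ vanishes
along the line $y=u_0x$. We solve~\eqref{4c} over this line. The functions $a$ and $b$ become polynomials
in~$x$, and $f$ becomes a polynomial $F(x)$ divisible by~$x^3$. The last equation in~\eqref{4c} takes the form
\[
x\frac{dp}{dx}+\mu p=\frac{F(x)}{x^2},\quad\text{where }\mu:=2u_0+\nu+4=4\pm\nu .
\]
As $\mu\notin\RR$, this equation has a polynomial solution $p_*$ with $p_*(0)=0$. For the same reason
there is $\tau\in\CC$ with $\re\tau>0$ and $\re(\mu\tau)<0$. Along the spiral $x=x_0e^{-\tau t}$, $t\geq0$,
the solution with initial value $p_0$ is
\[
p=p_*(x)+(p_0-p_*(x_0))\,e^{\mu\tau t}.
\]
We obtain a characteristic curve of finite length which starts at $q$ and along which $x$, $y$ and
$p$ tend to~$0$.
\end{proof}

Lemmas~\ref{lemmageneric} and~\ref{lemmaspecial} show that any two points of $\RR^{11}$ are
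equivalent. By Lemma~\ref{lemmachar} they are joined by a singular curve of minimal rank.

We now prove the claim about short curves. Fix $w=\Phi(t_0)$ as in section~\ref{hairs}. Fix also an open
ball $W\subset N$ and an open disk $D_0$ centered at $t_0$ whose closure does not meet~$\ZZ$. Apply
Proposition~\ref{prop1} with $E=\overline W$. For $t\in D_0$ let $\zeta_t$ be the image under $\Phi$ of the
segment from $t$ to~$t_0$.

Let $v\in W$ and let $(\beta_k)$ be the itinerary of the corresponding hair. Let $\beta_k'$ be the
path $\zeta_t$, followed by $\beta_k$ and then by $\rho\zeta_t$ reversed. For $0<|\lambda|<1$ the hair with
itinerary $(\lambda\beta'_k)$ starts at $\lambda\Phi(t)$. The product~\eqref{3a} telescopes, and the signature of this hair is
\[
(S,B,A,C)=\delta_\lambda(\sig\zeta_t\cdot v).
\]
Since $u'\neq0$, the map $(\lambda,t)\mapsto\lambda\Phi(t)$ is locally biholomorphic. Hence the map which
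sends $(\lambda,t,v)$ to the pair formed by the initial point and the signature is open.

We lift this hair so that it ends at the origin of $\RR^{11}$. By Lemma~\ref{lemmalift} we have to take
$a_0=-A$ and $b_0=-B$, so that $T=C-AB$, and then
\[
I(q)=5S+13T+6AB\quad\text{and}\quad z_0=-\re(S+T).
\]
The value of $I(q)$ determines $p_0$, because $xh\neq0$ at the initial point. The map
\[
(S,B,A,C)\mapsto(a_0,\,b_0,\,I(q),\,S+T)
\]
is a polynomial automorphism of~$\CC^4$. It follows that, for each $r\in(0,1)$, the points $(q,z_0)$ obtained from
$0<|\lambda|<r$, $t\in D_0$ and $v\in W$ form a non-empty open set. The additional hypotheses of
Lemma~\ref{lemmalift} hold with $D$ and $M$ independent of $\lambda$, $t$ and~$v$. So these points are
joined to the origin by singular curves of length at most~$cr$. Choosing $r<\varepsilon/c$ completes the
proof of Theorem~\ref{thm1}.

For Theorem~\ref{thm2} we omit the variables $a$ and $b$ and put $f:=x^3+x^4$. Then~\eqref{4a}
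and~\eqref{4b} hold for $\omega'$ without the first summand. In particular $d\re\omega'\not\equiv0$, and the
distribution is bracket generating. Equation~\eqref{4e} is unchanged, while~\eqref{4d} and~\eqref{4f} become
\[
\omega'=\eta_3+\eta_4\quad\text{and}\quad dI=-5\eta_3-6\eta_4 .
\]
The estimates in the proof of Lemma~\ref{lemmalift} use only that $J\to0$ and $|f|\leq cr_k^3$. Thus a hair
with $5S+6B=I(q)$ lifts to a rectifiable characteristic curve from $q$ to the origin of $\CC^3$, and
the integral of $\omega'$ over it is $S+B$. By Proposition~\ref{prop1} this integral can be given any value. So
Lemma~\ref{lemmageneric} holds, with $Z$ now the $z$-axis. The proof of Lemma~\ref{lemmaspecial} also applies,
with $d\omega'=0$ on the hyperplane $x=0$. This proves Theorem~\ref{thm2}.

\section{Proof of Theorem~\ref{thm3}}\label{proof3}

We first construct the set $K$. For $k\geq0$ put
\[
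l_k:=2^{-k-1}(1+2^{-k}),\quad d_k:=l_k-2l_{k+1}=4^{-k-1},\quad
\varepsilon_k:=2^{-k(k+1)/2}.
\]
The only square of generation $0$ is $[0,1]^2$. A square $Q$ of generation $k$ has side~$l_k$. Its
\emph{children} are the four closed squares of side $l_{k+1}$ in the corners of $Q$, and they belong to
generation $k+1$. Let $K$ be the set of points that lie in a square of every generation. Its area is
$\lim_{k\to\infty}4^kl_k^2=\frac14$.

Let $R(Q)$ be the open square of side $d_k$ with the same center as $Q$ and with sides parallel to the axes. Its
closure meets each child of $Q$ in one corner. The squares $R(Q)$ are pairwise disjoint. Let $X(Q)$ be the union
of $\partial R(Q)$ and the boundaries of the children of~$Q$. This is a connected graph of length at most $8l_k$,
and it meets none of the squares $R(Q')$. It contains the lower left corners of $Q$, of $R(Q)$ and of the children of~$Q$.

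Next we define the distribution. Choose smooth functions $\chi,\psi_0,\psi_1,\psi_2$ with compact support in
$(0,1)$ such that $\int\chi=1$, the supports of the $\psi_j$ are disjoint, and $\psi_j=1$ near $(j+1)/4$. Let
$\phi_Q$ be the composition of a translation and a dilation which maps $R(Q)$ onto $(0,1)^2$. With coordinates
$(w_1,w_2)$ on $\RR^2$ we put
\[
A_j:=\sum_{k=0}^\infty\varepsilon_k\sum_{Q\text{ of generation }k}
\phi_Q^*\bigl(\chi(w_1)\psi_j(w_2)\,dw_1\bigr),\quad j=0,1,2 .
\]
The $C^m$-norm of the $k$-th term is $O(\varepsilon_kd_k^{-m-1})$. This is summable for every $m$, so the forms
$A_j$ are smooth. Outside the squares $R(Q)$ they vanish together with all derivatives.

On $\RR^4$, with real coordinates $(w_1,w_2,a,b)$, let
\[
\omega:=a\,db+A_0-aA_1+bA_2 .
\]
Since $d\omega(\partial_a,\partial_b)=1$, the kernel of $dz-\omega$ has step two. As $A_1\wedge A_2=0$, we have
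\[
d\omega=(da-A_2)\wedge(db-A_1)+dA_0-a\,dA_1+b\,dA_2 .
\]
Consider a Lipschitz curve in $\RR^2$ at whose points $dA_0$, $dA_1$ and $dA_2$ vanish. By Lemma~\ref{lemmachar},
its lift to $\RR^5$ defined by
\begin{equation}\label{6a}
da=A_2,\quad db=A_1,\quad dz=A_0+b\,da
\end{equation}
is a singular curve.

The forms $dA_j$ vanish on the graphs $X(Q)$. They also vanish on the loops
\[
\ell_j(Q):=\phi_Q^{-1}\bigl(\partial([0,1]\times[0,(j+1)/4])\bigr),\quad j=0,1,2,
\]
because the functions $\psi_i$ are constant near $(j+1)/4$. We let $\ell_j(Q)$ start at the lower left corner of
$R(Q)$ and orient it clockwise. If $Q$ has generation $k$, then $\ell_j(Q)$ has length at most $4d_k$ and
\[
\int_{\ell_j(Q)}A_j=\varepsilon_k ,
\]
while $A_i$ vanishes on $\ell_j(Q)$ for $i\neq j$.

Let now $(w,a^*,b^*,z^*)\in K\times\RR^3$, and let $Q_k$ be the square of generation $k$ that contains~$w$.
Since $\varepsilon_0=1$ and $\varepsilon_{k-1}=2^k\varepsilon_k$, every real number has an expansion
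$\sum_{k\geq0}m_k\varepsilon_k$ with integers $m_k$ satisfying $0\leq m_k<2^k$ for $k\geq1$. We choose such
expansions
\[
b^*=\sum_{k=0}^\infty m_{k,1}\varepsilon_k\quad\text{and}\quad
a^*=\sum_{k=0}^\infty m_{k,2}\varepsilon_k .
\]
With $b_k:=\sum_{j\leq k}m_{j,1}\varepsilon_j$ we then choose an expansion
\[
z^*-\sum_{k=0}^\infty b_km_{k,2}\varepsilon_k=\sum_{k=0}^\infty m_{k,0}\varepsilon_k .
\]
The squares $Q_k$ and the integers $m_{k,j}$ form the itinerary of our curve.

At stage $k$ the curve starts at the lower left corner of $Q_k$ and follows a simple arc in $X(Q_k)$ to the lower
left corner of $R(Q_k)$. It runs $m_{k,1}$ times through $\ell_1(Q_k)$, then $m_{k,2}$ times through $\ell_2(Q_k)$,
and then $m_{k,0}$ times through $\ell_0(Q_k)$. A negative multiplicity means that the orientation is reversed.
Finally it follows a simple arc in $X(Q_k)$ to the lower left corner of $Q_{k+1}$. We fix the connecting arcs once and
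for all. For $k\geq1$ the length of stage $k$ is at most $16l_k+12\cdot2^kd_k$. Hence the stages form a
curve of finite length from $0$ to~$w$.

We lift this curve by~\eqref{6a}, starting at the origin. The lift has finite length, since the $A_j$ are bounded. During stage $k$ the
coordinates $b$, $a$ and $z$ increase by
\[
m_{k,1}\varepsilon_k,\quad m_{k,2}\varepsilon_k\quad\text{and}\quad
b_km_{k,2}\varepsilon_k+m_{k,0}\varepsilon_k,
\]
respectively. Thus the lift is a singular curve which ends at $(w,a^*,b^*,z^*)$.

Let $\mathcal F$ be the family of all these lifts, parametrized proportionally to arc length. Its set of endpoints is
$K\times\RR^3$. The part of a curve in $\mathcal F$ up to stage $k$ depends only on $Q_{k+1}$ and on finitely many
integers. Therefore $\bigcup_{\gamma\in\mathcal F}\gamma([0,1))$ is a countable union of non-constant rectifiable
curves, and so it has Hausdorff dimension one. This completes the proof of Theorem~\ref{thm3}.

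\section{Further examples}\label{examples}

Suppose that we add variables on which $\omega$ does not depend. A curve is then characteristic if its projection to
the original variables is. Hence there are polynomial distributions of corank one for which any two points are joined
by a singular curve in every dimension $n\geq7$, and such distributions of step two in every dimension $n\geq11$.
Likewise, there are smooth counterexamples of corank one and step two in every dimension $n\geq5$.

Next, consider the product of $k$ copies of the distribution in Theorem~\ref{thm1}. It is polynomial and has corank $k$
and step two. Its endpoint map is the product of the endpoint maps of the factors. A curve whose $k$ components have
minimal rank thus has minimal rank, and any two points of $\RR^{11k}$ are joined by such a curve. So the minimal rank
Sard conjecture fails for polynomial distributions of every corank.

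Finally, the polynomial example has its own version of Karpi\'nska's paradox. Fix a point $(q,z_0)$ as in
Lemma~\ref{lemmageneric}. The hairs used in the proof of that lemma have itineraries $(\beta^{g_k})$ with $g_k$ in the
countable group~$\Gamma$. The lift of the first $k$ pieces of a hair is determined by $(q,z_0)$ and
$g_0,\dots,g_{k-1}$. Without their endpoints, these singular curves therefore cover only countably many rectifiable
arcs, a set of Hausdorff dimension one. Their endpoints fill the five-dimensional space~$Z$.

\end{document}
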